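\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\UH}{\mathsf H}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\MI}{\mathbf I}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\Risk}{\mathcal R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dweak}{\delta_{\mathsf{weak}}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}
\title{The Bayes Risk of Phase Retrieval with\\ Haar and Unitarily Invariant Sensing Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
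We study the estimation of a unit vector in $\C^n$ from $m$ noisy intensity measurements taken with a subsampled Haar matrix. Dudeja, Ma and Maleki proved that the Bayes risk is asymptotically trivial when $m/n\to\delta<2$ and the noise level is positive. We compute the limiting risk for every positive noise level and all but countably many $\delta$, and we find the weak recovery threshold at every noise level. This follows from a proof of the replica formula for the mutual information of complex generalized linear models with bi-unitarily invariant sensing matrices, with no high temperature assumption. In the noiseless problem we locate the transition to within one measurement: the risk is $1-O(\sqrt{\ln n/n})$ for all $m\le 2n-1$, while it is known to vanish for $m\ge 2n$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
In phase retrieval, a signal $\bm x_\star\in\C^n$ is observed through a known matrix $\bm A\in\C^{m\times n}$ and the intensities
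\begin{equation}\label{eq:model}
y_i=m|(\bm A\bm x_\star)_i|^2+\sigma\epsilon_i,\qquad \epsilon_i\overset{\text{i.i.d.}}{\sim}\mathcal N(0,1),\qquad i=1,\dots,m .
\end{equation}
The matrices used in imaging often have orthonormal columns. The usual random model for them is the \emph{subsampled Haar model}, in which $\bm A$ consists of $n$ columns of a Haar unitary matrix of size $m$ and $\bm x_\star$ is uniform on the unit sphere. The best possible accuracy is measured by the Bayes risk
\[
\Risk_{m,n}(\sigma)=\E\big\|\bm x_\star\bm x_\star^\UH-\E[\bm x_\star\bm x_\star^\UH\mid\bm y,\bm A]\big\|^2 .
\]
The zero estimator has risk $1$. If $\Risk_{m,n}\to1$, every estimator is asymptotically orthogonal to $\bm x_\star$.

Dudeja, Ma and Maleki \cite{DMM} showed that $\Risk_{m,n}(\sigma)\to1$ if $\sigma>0$ and $m/n\to\delta<2$. The constant $2$ is sharp as $\sigma\to0$. Their theorem does not give the threshold at a fixed noise level, and it does not apply when $\sigma=0$ or $m/n\to2$. They also asked for the value of the risk above the threshold, and for an extension to other unitarily invariant ensembles. This paper addresses these questions.

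\subsection{Our main contribution}
For $p\in[0,1)$, let $\omega\sim\CN(0,p)$, $G\sim\CN(0,1)$ and $\epsilon\sim\mathcal N(0,1)$ be independent. For $\delta>1$ and $\sigma>0$ define
\[
\Phi_{\delta,\sigma}(p)=\MI\big(\omega;\ |\omega+\sqrt{1-p}\,G|^2+\sigma\epsilon\big)-D_\delta(p),\qquad
D_\delta(p)=\int_0^p\frac{s\dd s}{(1-s)(\delta-1+s)} .
\]

\begin{theorem}\label{thm:haar}
Consider the subsampled Haar model with $\sigma>0$ and $m/n\to\delta>1$. If $\Phi_{\delta,\sigma}$ has a unique maximizer $p_\star$, then
\[
\lim\Risk_{m,n}(\sigma)=1-\Big(\frac{\delta p_\star}{\delta-1+p_\star}\Big)^2 .
\]
For each $\sigma$, the maximizer is unique for all but countably many $\delta$. Moreover, let
\[
\dweak(\sigma)=\inf\{\delta>1:\ \max_p\Phi_{\delta,\sigma}(p)>0\}.
\]
Then $\Risk_{m,n}(\sigma)\to1$ for every $\delta<\dweak(\sigma)$, and $\limsup\Risk_{m,n}(\sigma)<1$ for every $\delta>\dweak(\sigma)$.
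\end{theorem}

Without noise, a single measurement separates a trivial risk from exact recovery.

\begin{theorem}\label{thm:noiseless}
In the subsampled Haar model there is an absolute constant $C$ such that
\[
\Risk_{m,n}(\sigma)\ge 1-C\sqrt{\frac{\ln n}{n}}\qquad\text{for all } 2\le n\le m\le 2n-1\text{ and all }\sigma\ge0 .
\]
If $m\ge2n$, then $\Risk_{m,n}(0)=0$.
\end{theorem}

The last sentence of Theorem \ref{thm:noiseless} is known \cite{BCE,HRWX}. The lower bound is new, and it contains the theorem of \cite{DMM}.

Theorem \ref{thm:haar} is a special case of a result for general ensembles. Write $\bm x=\sqrt n\,\bm x_\star$ and $\bm z=\sqrt m\,\bm A\bm x_\star$, and assume the following as $m/n\to\delta\in(0,\infty)$.
\begin{enumerate}
\item[(A1)] $\bm A=\bm U\bm\Lambda\bm V^\UH$, where $\bm U,\bm V$ are independent Haar unitary matrices. The $m\times n$ diagonal matrix $\bm\Lambda$ is deterministic with bounded operator norm. The empirical law of the $n$ eigenvalues of $\bm\Lambda^\UH\bm\Lambda$ converges to a law $\nu$ of mean one.
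\item[(A2)] Either $\bm x_\star$ is uniform on the unit sphere, or the entries of $\bm x$ are i.i.d., bounded and non-constant, with $\E|x_1|^2=1$.
\item[(A3)] $y_i=\varphi(z_i)+\sigma\epsilon_i$, where $\sigma>0$ and $\varphi:\C\to\R$ is continuous with polynomial growth.
\end{enumerate}
The prior, the spectrum and the channel enter through three scalar functions:
\[
I_x(r)=\MI(x_1;\sqrt r\,x_1+G),\qquad
\ell_\gamma(w)=\int\ln(1+\delta\gamma\lambda w)\,\nu(\mathrm d\lambda),\qquad
\psi(w)=\MI\big(Z;\varphi(Z)+\sigma\epsilon\mid\omega\big).
\]
Here $w\in[0,1]$ and $Z=\omega+\sqrt w\,G$ with $\omega\sim\CN(0,1-w)$. For the uniform prior we set $I_x(r)=\ln(1+r)$. For a continuous function $g$ on $[0,1]$, write
\[
g^\circ(\gamma)=\max_{w\in[0,1]}\big[g(w)-\ln(1+\gamma w)\big],\qquad\gamma\ge0 .
\]

\begin{theorem}\label{thm:general}
Assume \textup{(A1)--(A3)}.
\begin{enumerate}
\item The mutual information satisfies
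\begin{equation}\label{eq:RS}
\lim\frac1m\MI(\bm x;\bm y\mid\bm A)=\inf_{r,\gamma\ge0}\Big\{\frac{I_x(r)+\ell_\gamma^\circ(r)}{\delta}+\psi^\circ(\gamma)\Big\}.
\end{equation}
\item Let $\varphi(z)=|z|^2$, and suppose that the prior is uniform or that $\nu(\{0\})=0$. Let $r_\star$ be the largest value of $r$ among the minimizers in \eqref{eq:RS}, and put $q(\sigma)=1-I_x'(r_\star)$. Then for all $\sigma'>\sigma$,
\begin{equation}\label{eq:sandwich}
1-q(\sigma)^2\le\liminf\Risk_{m,n}(\sigma)\le\limsup\Risk_{m,n}(\sigma)\le1-q(\sigma')^2 .
\end{equation}
In particular $q$ is nonincreasing, and $\Risk_{m,n}(\sigma)\to1-q(\sigma)^2$ for all but countably many $\sigma$.
\end{enumerate}
\end{theorem}

Appendix \ref{app:replica} shows that \eqref{eq:RS} is the formula in Conjecture 2.1 of Maillard, Loureiro, Krzakala and Zdeborov\'a \cite{MLKZ}. The choice of an identity nonlinearity in Proposition \ref{prop:transfer} below also gives the formula for linear models; see \eqref{eq:linear}.

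\subsection{Related Work}
\paragraph{Gaussian Sensing Matrices} Mondelli and Montanari \cite{MM} found the weak recovery threshold for Gaussian matrices. Barbier et al.\ \cite{BKMMZ} proved the replica formula for real Gaussian generalized linear models. Maillard et al.\ \cite{MLKZ} treated complex Gaussian matrices and, for a Gaussian prior, products of a Gaussian matrix with an arbitrary matrix. Linear models with products of random matrices were treated in \cite{BMMK}. These classes do not contain the subsampled Haar model.

\paragraph{Predictions for Invariant Sensing Matrices} The formula that we prove is not ours. It was derived with the replica method for linear models in \cite{TUK,TCVS} and for generalized linear models in \cite{Kab,TK,MLKZ}; see also \cite{Reeves}. An all-or-nothing transition at $\delta=2$ for the noiseless Haar model is described in \cite{MLKZ}, at the level of the ratio $m/n$.

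\paragraph{Rigorous Results for Invariant Sensing Matrices} Besides \cite{DMM}, the closest result is that of Li, Fan, Sen and Wu \cite{LFSW}, who proved the formula for linear models whose spectrum is sufficiently narrow. Spectral methods and message passing are analyzed in \cite{DBMM,ZJVM}, and \cite{ZJVM} records the general formula as open. There has been recent progress on orthogonally invariant spin glasses and perceptrons \cite{FMWW,OAI1,OAI2}, at all temperatures in the last two papers. Those models have no planted signal, and we do not use these results.

\paragraph{Identifiability} A generic family of $2n$ vectors determines almost every signal up to phase \cite{BCE,HRWX}. A generic family of $2n-1$ vectors does not \cite{HRWX}, and Xu \cite{Xu} showed that no such family does. Failure of uniqueness alone still allows a nontrivial risk, for example if there are few solutions. Theorem \ref{thm:noiseless} excludes this for Haar matrices.

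\paragraph{Proof Techniques} We start from a Gaussian observation of $\bm z$, for which $\bm U$ is irrelevant, and replace its coordinates by the true measurements one at a time. The coordinates not yet replaced remain rotation invariant, and this lets us compute each increment. Computing increments by a conditional central limit theorem \cite{DF} goes back, for Gaussian matrices, to Reeves and Pfister \cite{RP}. Our lower bound on the information is a contact point argument, in the spirit of adaptive interpolation \cite{BM} and of the Hamilton--Jacobi method \cite{DM}. The concavity it needs is a form of Costa's inequality \cite{Costa}. Perturbation by weak side information is standard \cite{BKMMZ,MM}. Theorem \ref{thm:noiseless} uses a second moment conditioned on $\bm y$, as in \cite{DMM}, after rewriting the problem as a negatively spiked Wishart model \cite{PWBM}.

\subsection{Notation}
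We write $\|\cdot\|$ for the Euclidean and Frobenius norms, $\langle\bm a,\bm b\rangle=\bm a^\UH\bm b$, and $\MI$ for mutual information in nats. The law $\CN(\mu,w)$ is the circular complex Gaussian with mean $\mu$ and variance $w$; it is a point mass if $w=0$. All noise variables are independent of each other and of the other randomness. The letter $C$ denotes constants that do not depend on $m,n$. Conditioning on $\bm A$ or on $(\bm U,\bm V)$ gives the same posterior, and we do not distinguish the two. Under (A1) and (A2), the vector $\bm z$ is unitarily invariant, $\|\bm z\|^2\le Cm$, and $\|\bm z\|^2/m\to1$ in probability. Hence any fixed number of its coordinates converge in law to independent $\CN(0,1)$ variables, with all moments bounded.

\subsection{Outline}
Section \ref{sec:MI} proves \eqref{eq:RS}. Section \ref{sec:risk} deduces \eqref{eq:sandwich} and Theorem \ref{thm:haar}. Section \ref{sec:noiseless} proves Theorem \ref{thm:noiseless} by a separate argument. The auxiliary lemmas are proved in Appendices \ref{app:MI} and \ref{app:noiseless}.

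\section{Asymptotic Analysis of the Mutual Information}\label{sec:MI}
We use slightly more general observations in this section. Let $a,a_1,a_2,\dots$ be i.i.d.\ bounded real random variables, which are revealed to the observer. Let $\varphi(z,a)$ be continuous, with polynomial growth and with values in a fixed Euclidean space. Put
\[
Y_i=\varphi(z_i,a_i)+N_i,\qquad \psi(w)=\MI\big(Z;\varphi(Z,a)+N\mid\omega,a\big),
\]
where $N,N_i$ are standard real Gaussian vectors and $Z=\omega+\sqrt w\,G$ as before. This includes (A3), after dividing by $\sigma$. It also includes complex Gaussian channels, after separating real and imaginary parts. For $\eta\ge0$ we add the side information
\[
\bm S=\sqrt\eta\,\bm x+\bm G',\qquad\bm G'\sim\CN(\bm0,\bm I_n).
\]
The main step shows that the effect of the Haar rotation $\bm U$ is determined by the Gaussian channel.

\begin{proposition}\label{prop:transfer}
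Assume \textup{(A1)} and \textup{(A2)}, and fix $\eta\ge0$. Let $\bm G\sim\CN(\bm0,\bm I_m)$, and suppose that
\[
\frac1m\MI(\bm x;\bm S,\sqrt\gamma\,\bm z+\bm G\mid\bm A)\to F_0(\gamma)\qquad\text{for every }\gamma\ge0 .
\]
Then
\[
\frac1m\MI(\bm x;\bm S,Y_1,\dots,Y_m\mid\bm A,\bm a)\to\inf_{\gamma\ge0}\big[F_0(\gamma)+\psi^\circ(\gamma)\big].
\]
\end{proposition}

\subsection{Preliminaries}
\begin{fact}[I-MMSE identities, \cite{GSV,PP}]\label{fact:immse}
Let $\bm h\in\C^d$ have finite moments of all orders, let $\mathcal F$ be side data, and let $\bm G\sim\CN(\bm 0,\bm I_d)$. Let $\bm C_s$ be the covariance of $\bm h$ given $\mathcal F$ and $\sqrt s\,\bm h+\bm G$. Then
\[
\frac{\mathrm d}{\mathrm ds}\MI(\bm h;\sqrt s\,\bm h+\bm G\mid\mathcal F)=\E\,\Tr\,\bm C_s,\qquad
\frac{\mathrm d}{\mathrm ds}\E\,\Tr\,\bm C_s\le-\E\|\bm C_s\|^2 .
\]
\end{fact}
The second relation becomes an equality if one also subtracts the expected squared norm of the pseudo-covariance. The next four lemmas are proved in Appendix \ref{app:MI}.

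\begin{lemma}\label{lem:scalar}
The function $\psi$ is continuous and nondecreasing on $[0,1]$, $\psi(0)=0$, and $e^\psi$ is concave. If $\varphi$ is Lipschitz in $z$, or if $\varphi=|z|^2/\sigma$, then $\psi^\circ(\gamma)=0$ for all large $\gamma$.
\end{lemma}

Suppose that $\theta$ is hidden, $T$ is revealed, and one observes $Y=f(\theta,T)+N$, with $N$ standard Gaussian in $\R^p$. The \emph{information density} is $\imath_f=\ln\big(p(Y\mid\theta,T)/p(Y\mid T)\big)$. Its mean is $\MI(\theta;Y\mid T)$.

\begin{lemma}[Stability]\label{lem:stability}
If $\Delta^2=\E\|f(\theta,T)-g(\theta,T)\|^2$ and the two models use the same $N$, then $\E|\imath_f-\imath_g|\le4(\sqrt p\,\Delta+\Delta^2)$.
\end{lemma}

For $0\le k\le m$ and $\gamma\ge0$, the \emph{interpolating model} reveals $\bm U,\bm V,\bm a$ and observes
\begin{equation}\label{eq:interp}
\bm S,\qquad Y_1,\dots,Y_k,\qquad \xi_i=\sqrt\gamma\,z_i+G_i\quad(k<i\le m).
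\end{equation}

\begin{lemma}[Concentration]\label{lem:conc}
For fixed $\gamma$ and $\eta$, the information density of \eqref{eq:interp} satisfies $\E|\imath-\E\imath|=o(m)$, uniformly in $k$.
\end{lemma}

\begin{lemma}[Concentration of overlaps]\label{lem:pure}
Consider a sequence of such models, indexed by $d\to\infty$. Suppose that one block of the observations is $\sqrt s\,\bm h+\bm G$, where $\bm h=\bm h(\theta,T)\in\C^d$ and $\|\bm h\|^2\le Cd$, and that the other blocks do not depend on $s$. Assume that $\imath/d\to j(s)$ in $L^1$ for every $s>0$, where $j$ is deterministic and differentiable at $s_0>0$. Let $\hat{\bm h}$ and $\bm C$ be the posterior mean and covariance of $\bm h$ at $s=s_0$. Then
\[
\frac1d\|\bm h-\hat{\bm h}\|^2\to j'(s_0)\ \text{ in }L^1,\qquad \E\|\bm C\|^2=o(d^2).
\]
\end{lemma}

\subsection{Replacing One Measurement}
By Lemma \ref{lem:stability}, it suffices to prove Proposition \ref{prop:transfer} for bounded Lipschitz $\varphi$. Indeed, an approximation of $\varphi(Z,a)$ in $L^2$ changes the normalized information only slightly, and changes $\psi$ and $\psi^\circ$ uniformly slightly. We assume this until the proposition is proved.

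Let $mF_m(k,\gamma)$ be the mutual information between $\bm x$ and the observations \eqref{eq:interp}, given $\bm U,\bm V,\bm a$. Let $\mathcal G$ consist of all the data in \eqref{eq:interp} except $\xi_{k+1}$, together with $\bm U,\bm V,\bm a$. By the chain rule,
\begin{equation}\label{eq:incr}
m\big[F_m(k+1,\gamma)-F_m(k,\gamma)\big]=\MI(z_{k+1};Y_{k+1}\mid\mathcal G)-\MI(z_{k+1};\xi_{k+1}\mid\mathcal G).
\end{equation}
The right side is at most $C(1+\gamma)$ in absolute value. By Fact \ref{fact:immse}, $F_m$ is concave, nondecreasing and $C$-Lipschitz in $\gamma$. Every subsequence therefore has a further subsequence along which
\[
F_m(\lfloor tm\rfloor,\gamma)\to F(t,\gamma)
\]
locally uniformly on $[0,1]\times[0,\infty)$. We work along such a subsequence. The limit is locally Lipschitz, and is concave and nondecreasing in $\gamma$. We have $F(0,\cdot)=F_0$. The value $F(1):=F(1,\gamma)$ does not depend on $\gamma$, and it is the quantity to be computed.

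Call $(t,\gamma)\in(0,1)\times(0,\infty)$ \emph{regular} if $F(t,\cdot)$ is differentiable at $\gamma$. Put
\[
H(\gamma,w)=\psi(w)-\ln(1+\gamma w).
\]

\begin{lemma}\label{lem:cavity}
At a regular point there is a unique $w=w(t,\gamma)\in[0,1]$ such that
\[
\partial_\gamma F(t,\gamma)=(1-t)\frac{w}{1+\gamma w}.
\]
With $k=\lfloor tm\rfloor$, the increment \eqref{eq:incr} converges to $H(\gamma,w)$.
\end{lemma}

\begin{proof}
Put $d=m-k$, $\bm h=(z_{k+1},\dots,z_m)$ and $u=\partial_\gamma F(t,\gamma)/(1-t)$. Let $\bm h^1,\bm h^2$ be two independent samples from the posterior in \eqref{eq:interp}, and let $\hat{\bm h}$ be its mean. We have $\E|\langle\bm h^1-\hat{\bm h},\bm h^2-\hat{\bm h}\rangle|^2=\E\|\bm C\|^2$. So by Lemmas \ref{lem:conc} and \ref{lem:pure}, the Gram matrix of $\bm h^1-\hat{\bm h}$ and $\bm h^2-\hat{\bm h}$, divided by $d$, converges to $u\bm I_2$ in probability.

Multiply the last $d$ rows of $\bm U$, and the vector $(\xi_i)_{i>k}$, by the same unitary matrix. This preserves the joint law of the model and does not change the posterior of $\bm x$. Hence the pair $(\bm h^1-\hat{\bm h},\bm h^2-\hat{\bm h})$ has a unitarily invariant law. The first coordinates of these two vectors therefore converge jointly to independent $\CN(0,u)$ variables. Computing the mean and variance of the posterior average of a bounded continuous function gives:
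\begin{equation}\label{eq:clt}
\text{the centered posterior law of }z_{k+1}\text{ converges weakly, in probability, to }\CN(0,u).
\end{equation}

We now remove $\xi_{k+1}$. Let $\pi_m$ be the law of $z_{k+1}$ given $\mathcal G$. Since $\E|z_{k+1}|^4\le C$, the pairs $(\pi_m,\xi_{k+1})$ are tight when measures carry the Wasserstein metric $W_2$. Let $(\pi,\xi)$ be a limit in law. The posterior in \eqref{eq:clt} is proportional to $e^{-|\xi_{k+1}-\sqrt\gamma z|^2}\pi_m(\mathrm dz)$. This reweighting and the centering are continuous operations. Thus, almost surely, $e^{-|\xi-\sqrt\gamma z|^2}\pi(\mathrm dz)$ is proportional to a circular Gaussian law of variance $u$.

If $u=0$, then $\pi$ is a point mass. If $u>0$, divide by the weight. Because $\pi$ is a finite measure, we must have $1/u>\gamma$, and $\pi$ is Gaussian. In both cases
\[
\pi=\CN(\omega,w),\qquad w=\frac{u}{1-\gamma u},
\]
for some random $\omega$. The mean measure $\E\pi$ is $\CN(0,1)$. Taking characteristic functions gives $w\le1$ and $\omega\sim\CN(0,1-w)$. This identifies the law of every limit $\pi$.

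Each term of \eqref{eq:incr} is the expectation of a functional of $\pi_m$, namely the information in a fixed channel with input law $\pi_m$. These functionals are $W_2$-continuous, by Lemma \ref{lem:stability} applied to an optimal coupling. They are bounded by $C(1+\int|z|^2\dd\pi_m)$, which is uniformly integrable. The two terms therefore converge to $\psi(w)$ and $\ln(1+\gamma w)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}
Almost every point is regular. By Fubini's theorem, Lemma \ref{lem:cavity} and bounded convergence, for almost every $\gamma$ we have
\begin{equation}\label{eq:integral}
F(t,\gamma)-F(s,\gamma)=\int_s^tH\big(\gamma,w(\tau,\gamma)\big)\dd\tau\qquad\text{for all }0\le s\le t\le1 .
\end{equation}

\paragraph{Upper bound.} We have $H(\gamma,w)\le\psi^\circ(\gamma)$. So \eqref{eq:integral} gives $F(1)\le F_0(\gamma)+\psi^\circ(\gamma)$ for almost every $\gamma$, and by continuity for every $\gamma$.

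\paragraph{Lower bound.} Define
\[
K(t)=\min_{\gamma\ge0}\big[F(t,\gamma)+(1-t)\psi^\circ(\gamma)\big].
\]
Since $F$ is nondecreasing in $\gamma$ and $\psi^\circ$ vanishes for large $\gamma$, the minimum is attained in a fixed compact interval. Thus $K$ is Lipschitz. Also $K(0)$ is the claimed limit and $K(1)=F(1)$. It remains to show that $K$ is nondecreasing.

Fix $t\in(0,1)$ and a minimizer $\gamma_0$. The maximizers of $H(\gamma_0,\cdot)$ are the points where the concave function $e^\psi$ touches a line lying above it. They therefore form an interval $[w_-,w_+]$. By Danskin's theorem, the right derivative of $\psi^\circ$ at $\gamma_0$ is $-w_-/(1+\gamma_0w_-)$. If $\gamma_0>0$, the left derivative is $-w_+/(1+\gamma_0w_+)$. Minimality of $\gamma_0$ gives
\begin{equation}\label{eq:contact}
\partial_\gamma^+F(t,\gamma_0)\ge\frac{(1-t)w_-}{1+\gamma_0w_-},\qquad\text{and, if }\gamma_0>0,\qquad
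\partial_\gamma^-F(t,\gamma_0)\le\frac{(1-t)w_+}{1+\gamma_0w_+}.
\end{equation}
If $\gamma_0=0$, then $w_+=1$ because $\psi$ is nondecreasing.

Let $(\tau,\gamma)\to(t,\gamma_0)$ through regular points. The function $F$ is continuous, and concave in $\gamma$. So every limit point of $\partial_\gamma F(\tau,\gamma)$ is at least $\partial_\gamma^+F(t,\gamma_0)$, and is at most $\partial_\gamma^-F(t,\gamma_0)$ when $\gamma_0>0$. By \eqref{eq:contact}, every limit point of $w(\tau,\gamma)$ lies in $[w_-,w_+]$. Hence $H(\gamma,w(\tau,\gamma))\to\psi^\circ(\gamma_0)$.

Apply \eqref{eq:integral} on $[t-s,t]$ and let $\gamma\to\gamma_0$ through values for which it holds. This gives $F(t,\gamma_0)-F(t-s,\gamma_0)=s\psi^\circ(\gamma_0)+o(s)$ as $s\downarrow0$. Therefore
\[
K(t)-K(t-s)\ge F(t,\gamma_0)-F(t-s,\gamma_0)-s\psi^\circ(\gamma_0)=o(s).
\]
So $K'\ge0$ wherever it exists, and $K(1)\ge K(0)$. The value of $F(1)$ does not depend on the subsequence, which completes the proof.\qed

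\subsection{Proof of the Information Formula}
We apply Proposition \ref{prop:transfer} once for each Haar factor.

First take $m=n$ and $\bm\Lambda=\bm I$ in the proposition. Then $F_0(r)=I_x(r+\eta)$. For the uniform prior this follows from Lemma \ref{lem:stability}, by comparing a Gaussian vector $\bm g$ with $\sqrt n\,\bm g/\|\bm g\|$. Choose $a\sim\nu$ and the complex linear channel $\sqrt{\delta\gamma a}\,z+G$, for which $\psi=\ell_\gamma$. The limit of the information per coordinate is then $\inf_r[I_x(r+\eta)+\ell_\gamma^\circ(r)]$.

Return to the original $\bm A$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\bm\Lambda^\UH\bm\Lambda$. Observing $\sqrt\gamma\,\bm z+\bm G$ is equivalent to observing $\sqrt{(m/n)\gamma\lambda_i}\,(\bm V^\UH\bm x)_i+G_i$ for $i\le n$. The order of the $\lambda_i$ is irrelevant because $\bm V$ is Haar. After sorting both sequences, $n^{-1}\sum_i\E(\sqrt{a_i}-\sqrt{\lambda_i})^2\to0$. Lemma \ref{lem:stability} thus gives
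\begin{equation}\label{eq:linear}
\frac1n\MI(\bm x;\bm S,\sqrt\gamma\,\bm z+\bm G\mid\bm A)\to\inf_{r\ge0}\big[I_x(r+\eta)+\ell_\gamma^\circ(r)\big].
\end{equation}
This verifies the hypothesis of Proposition \ref{prop:transfer} for $\bm A$. We conclude that
\begin{equation}\label{eq:RSeta}
\frac1m\MI(\bm x;\bm S,\bm y\mid\bm A)\to\mathcal I(\eta):=\inf_{r,\gamma\ge0}\Big\{\frac{I_x(r+\eta)+\ell^\circ_\gamma(r)}{\delta}+\psi^\circ(\gamma)\Big\}.
\end{equation}
The case $\eta=0$ is part 1 of Theorem \ref{thm:general}.

\section{From Mutual Information to Bayes Risk}\label{sec:risk}
From now on $\varphi(z)=|z|^2$. For data $\mathcal F$, put $\mathcal M(\mathcal F)=\E\|\E[\bm x_\star\bm x_\star^\UH\mid\mathcal F]\|^2$. This increases with $\mathcal F$, and $\Risk_{m,n}=1-\mathcal M(\bm A,\bm y)+o(1)$.

By Lemma \ref{lem:scalar}, we may restrict \eqref{eq:RSeta} to $\gamma\le\Gamma$ for a constant $\Gamma$. Since $\ell_\gamma(w)\le\delta\Gamma w$, we may then restrict $r$ to a bounded interval. As $I_x$ is strictly increasing, every minimizing $r$ lies in that interval, so $r_\star$ exists. Danskin's theorem and the concavity of $I_x$ give
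\begin{equation}\label{eq:slope}
\delta\,\mathcal I'(0+)=I_x'(r_\star)=1-q(\sigma).
\end{equation}
The mutual information in \eqref{eq:RSeta} is concave in $\eta$, with derivative $\E\|\bm x-\E[\bm x\mid\bm A,\bm y,\bm S]\|^2$. Bounding this derivative by the slope of the chord from $0$ gives, for every $\eta>0$,
\begin{equation}\label{eq:overlap}
\liminf\frac1n\E\big\|\E[\bm x\mid\bm A,\bm y,\bm S]\big\|^2\ge q(\sigma).
\end{equation}

\subsection{The Lower Bound}
Let $\eta>0$ be a point where $\mathcal I$ is differentiable, and put $u=\delta\mathcal I'(\eta)$. Let $\hat{\bm x}$ and $\bm C$ be the mean and covariance of $\bm x$ given $(\bm A,\bm y,\bm S)$. Apply Lemma \ref{lem:conc} with $k=m$, and Lemma \ref{lem:pure} with $\bm h=\bm x$. We obtain $\Tr\,\bm C/n\to u$ and $\|\bm C\|/n\to0$ in probability, and hence $\|\hat{\bm x}\|^2/n\to1-u$. The posterior mean of $\bm x\bm x^\UH$ is $\hat{\bm x}\hat{\bm x}^\UH+\bm C$, so
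\[
\mathcal M(\bm A,\bm y)\le\mathcal M(\bm A,\bm y,\bm S)\to(1-u)^2 .
\]
Letting $\eta\downarrow0$ and using \eqref{eq:slope} proves the first inequality in \eqref{eq:sandwich}.

\subsection{Removing the Side Information}
For the upper bound we must show that weak side information helps only by fixing the global phase. Fix $\sigma'>\sigma$, and define $\sigma''$ by $\sigma^{-2}=(\sigma')^{-2}+(\sigma'')^{-2}$. Observing $\bm y$ is equivalent to observing two conditionally independent copies $\bm y',\bm y''$ with noise levels $\sigma',\sigma''$. Put $\mathcal D_k=(\bm A,\bm y',y_1'',\dots,y_k'')$.

By \eqref{eq:overlap} at level $\sigma'$, we can let $\eta=\eta_m\to0$ so slowly that $\eta m\to\infty$ and
\begin{equation}\label{eq:slow}
\liminf\frac1n\E\big\|\E[\bm x\mid\mathcal D_0,\bm S]\big\|^2\ge q(\sigma').
\end{equation}
By the chain rule, the sum over even $k$ of $\MI(\bm S;y''_{k+1},y''_{k+2}\mid\mathcal D_k)$ is at most $\MI(\bm S;\bm x)\le\eta n$. So there is $k\le\sqrt\eta\,m$ with
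\begin{equation}\label{eq:small}
\MI(\bm S;y''_{k+1},y''_{k+2}\mid\mathcal D_k)\to0 .
\end{equation}
Fix this $k$ and write $\mathcal D=\mathcal D_k$.

\begin{proposition}\label{prop:remove}
We have $\E\big\|\E[\bm z\bm z^\UH\mid\mathcal D,\bm S]-\E[\bm z\bm z^\UH\mid\mathcal D]\big\|^2=o(m^2)$.
\end{proposition}

\begin{proof}
The entries of $\bm z\bm z^\UH$ have bounded moments, $k=o(m)$, and the indices above $k$ are exchangeable. It therefore suffices to show that the entry $(i,j)=(k+1,k+2)$ of the difference tends to zero in probability.

Let $\mathcal G$ be $\mathcal D$ without $y_i',y_j'$. Let $\pi_m$ and $\tilde\pi_m$ be the laws of $\bm h=(z_i,z_j)$ given $\mathcal G$ and given $(\mathcal G,\bm S)$. The laws given $\mathcal D$ and $(\mathcal D,\bm S)$ are obtained by reweighting these with
\[
L(\bm h)=\exp\Big(-\frac{(y_i'-|h_1|^2)^2+(y_j'-|h_2|^2)^2}{2(\sigma')^2}\Big).
\]
The tuple $(\pi_m,\tilde\pi_m,y_i',y_j')$ is tight for the weak topology. Consider a limit in law, with measures $\pi,\tilde\pi$. Both have mean $\CN(\bm0,\bm I_2)$, so almost surely both integrate $e^{\|\bm h\|^2/2}$.

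By \eqref{eq:small} and Pinsker's inequality, the two reweighted limit measures almost surely predict the same law for $(y_i'',y_j'')$. Gaussian convolution is injective, so they give the same law to $(|h_1|^2,|h_2|^2)$. The weight $L$ is a positive function of this pair. Dividing by it shows that $\pi$ and $\tilde\pi$ also give the same law to this pair.

The observations in $(\mathcal G,\bm S)$ do not involve rows $i,j$ of $\bm U$. Rotating these two rows shows that the joint law of $(\pi,\tilde\pi)$ is unchanged when both measures are rotated by a fixed $2\times2$ unitary matrix. Hence, almost surely,
\[
\int|\bm v^\UH\bm h|^{2p}\dd\pi=\int|\bm v^\UH\bm h|^{2p}\dd\tilde\pi\qquad\text{for all }p\in\mathbb N .
\]
This holds first for a countable dense set of unit vectors $\bm v$, and then for all $\bm v\in\C^2$. The coefficients of these polynomials in $(\bm v,\bar{\bm v})$ are nonzero multiples of the moments of the matrix $\bm h\bm h^\UH$, and every moment occurs. The exponential moment bound now shows that $\bm h\bm h^\UH$ has the same law under $\pi$ and $\tilde\pi$.

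Finally, $\E[z_i\bar z_j\mid\mathcal D]=\int h_1\bar h_2L\dd\pi_m\big/\int L\dd\pi_m$, and the same formula with $\tilde\pi_m$ gives $\E[z_i\bar z_j\mid\mathcal D,\bm S]$. This ratio is continuous in $(\pi_m,y_i',y_j')$, and it depends on the measure only through the law of $\bm h\bm h^\UH$. So the difference tends to zero in probability.
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:sandwich}]
Fix $\tau\in(0,1)$, and let $\bm P$ be the spectral projector of $\bm A^\UH\bm A$ on $(\tau,\infty)$. Then $\bm P\bm x$ is the image of $\bm z$ under a known linear map of norm at most $C/\sqrt\tau$. Put $\hat{\bm x}=\E[\bm x\mid\mathcal D,\bm S]$. A matrix of second moments dominates the outer product of the mean. So Proposition \ref{prop:remove} gives
\[
\sqrt{\mathcal M(\bm A,\bm y)}\ge\frac1n\Big(\E\big\|\E[\bm P\bm x\bm x^\UH\bm P\mid\mathcal D,\bm S]\big\|^2\Big)^{1/2}-o(1)\ge\frac1n\E\|\bm P\hat{\bm x}\|^2-o(1).
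\]
In view of \eqref{eq:slow}, it remains to show that $\limsup n^{-1}\E\|(\bm I-\bm P)\hat{\bm x}\|^2\to0$ as $\tau\to0$. Let $\bm x_0=(\bm I-\bm P)\bm x$, and let $d_0$ be the rank of $\bm I-\bm P$. If $\nu(\{0\})=0$, the claim follows from $\E\|\bm x_0\|^2=d_0$.

Otherwise the prior is uniform and $n/d_0\le C$. Given $(\bm A,\bm P\bm x)$, the vector $\bm x_0$ is uniform on a sphere of radius at most $\sqrt n$ in $\C^{d_0}$. Its conditional Laplace transform therefore satisfies $\E e^{2\Re\langle\bm v,\bm x_0\rangle}\le e^{n\|\bm v\|^2/d_0}$. Jensen's inequality and the Donsker--Varadhan inequality give
\[
\E\|(\bm I-\bm P)\hat{\bm x}\|^2\le\frac n{d_0}\,\MI(\bm x_0;\bm y,\bm S\mid\bm A,\bm P\bm x)\le C(\tau+\eta)n .
\]
For the last step, the information in a Gaussian channel is at most a constant times the conditional variance of its input. Deleting $\bm x_0$ changes each $|z_i|^2$ by $O(\sqrt\tau)$ in $L^2$, which gives the stated bound.
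\end{proof}
This completes the proof of Theorem \ref{thm:general}.

\subsection{Proof of Theorem \ref{thm:haar}}
Here $\nu$ is the point mass at $1$ and $I_x(r)=\ln(1+r)$. The expression in \eqref{eq:RS} becomes
\[
\delta^{-1}\ln\big(1+\max(r,\delta\gamma)\big)+\psi^\circ(\gamma).
\]
Hence $q(\sigma)=\delta\gamma_\star/(1+\delta\gamma_\star)$, where $\gamma_\star$ is the largest minimizer of $\delta^{-1}\ln(1+\delta\gamma)+\psi^\circ(\gamma)$. We use two identities:
\[
\frac{\ln(1+\delta\gamma)}\delta=\min_{0<w\le1}\big[D_\delta(1-w)+\ln(1+\gamma w)\big],\qquad
\psi(w)=\min_{\gamma\ge0}\big[\psi^\circ(\gamma)+\ln(1+\gamma w)\big]\quad(w>0).
\]
In the first, differentiation shows that the unique minimizer is $w=1/(1+(\delta-1)\gamma)$. Both sides then vanish at $\gamma=0$ and have derivative $1/(1+\delta\gamma)$. The second holds because $e^\psi$ is positive, nondecreasing and concave. It has a supporting line of the form $c(1+\gamma w)$, with $\gamma\ge0$, at every $w>0$.

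Minimize $D_\delta(1-w)+\psi^\circ(\gamma)+\ln(1+\gamma w)$ in the two possible orders. The minimizing $\gamma$ correspond, through $w=1/(1+(\delta-1)\gamma)$, to the minimizers of
\[
D_\delta(1-w)+\psi(w)=\psi(1)-\Phi_{\delta,\sigma}(1-w).
\]
The last equality is the chain rule. Thus, if $p_\star$ is the largest maximizer of $\Phi_{\delta,\sigma}$,
\begin{equation}\label{eq:qhaar}
q(\sigma)=\frac{\delta p_\star}{\delta-1+p_\star}.
\end{equation}

The function $\Phi_{\delta,\sigma}(p)$ is jointly continuous in $(p,\sigma)$ by Lemma \ref{lem:stability}. It tends to $-\infty$ as $p\to1$, locally uniformly in $\sigma$. If the maximizer is unique, then $q(\sigma')\to q(\sigma)$ as $\sigma'\downarrow\sigma$, and \eqref{eq:sandwich} gives the limit of the risk.

For $\delta'>\delta$, the difference $\Phi_{\delta',\sigma}-\Phi_{\delta,\sigma}$ vanishes at $0$ and is strictly increasing. So every maximizer at $\delta'$ is at least every maximizer at $\delta$, and uniqueness can fail only for countably many $\delta$. The same monotonicity shows that $p_\star=0$ when $\delta<\dweak(\sigma)$. When $\delta>\dweak(\sigma)$, we have $\max\Phi_{\delta,\sigma'}>0$ for $\sigma'$ close to $\sigma$, and so $q(\sigma')>0$. The last two claims of the theorem follow from \eqref{eq:sandwich}.\qed

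\section{The Noiseless Problem}\label{sec:noiseless}
This section proves Theorem \ref{thm:noiseless}. By \cite[Theorem 1.2]{HRWX}, a generic matrix with $m\ge2n$ rows determines almost every signal up to phase. This property depends only on the range of the matrix. The range of $\bm A$ has the same law as that of a Gaussian matrix, which proves the last sentence of the theorem.

Noise can only increase the risk. So let $\sigma=0$ and $m\le2n-1$. We may assume that $m$ is large. Put
\[
k=m-n,\qquad\bm u=\bm A\bm x_\star,\qquad t_i=|u_i|^2 .
\]
We can write $t_i=E_i/\sum_jE_j$ with i.i.d.\ standard exponential variables $E_i$. Given $\bm t$, the phases of the $u_i$ are independent and uniform. Call this conditional law $\mu_{\bm t}$.

Given its range, $\bm A$ is a uniform orthonormal basis of that range, independent of $\bm u$. Given $\bm u$, the range is uniform among the $n$-dimensional subspaces containing $\bm u$. It can therefore be realized as $\ker\bm B$, where $\bm B$ is a $k\times m$ standard complex Gaussian matrix conditioned on $\bm B\bm u=\bm0$. Let $\bm u'$ be a sample from the posterior of $\bm u$ given $(\bm t,\bm B)$, and put $b=|\langle\bm u,\bm u'\rangle|^2$. Then
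\begin{equation}\label{eq:riskb}
1-\Risk_{m,n}(0)\le\E\big\|\E[\bm u\bm u^\UH\mid\bm t,\bm B]\big\|^2=\E b .
\end{equation}

\begin{lemma}\label{lem:second}
For every relatively open set $O\subset[0,1]$,
\[
\P(b\in O\mid\bm t)^2\le\iint\mathbf 1_{b\in O}\,(1-b)^{-k}\dd\mu_{\bm t}(\bm u)\dd\mu_{\bm t}(\bm u').
\]
\end{lemma}
\begin{proof}
Replace $\bm B$ by $\bm B_\alpha=\sqrt{1-\alpha}\,\bm B+\sqrt\alpha\,\bm B'$, with $\bm B'$ standard Gaussian. Its likelihood ratio against a standard Gaussian matrix is $L(\bm u)=\alpha^{-k}\exp(-(\alpha^{-1}-1)\|\bm B_\alpha\bm u\|^2)$. Write $\E_0$ for expectation under the standard Gaussian law. A Gaussian integral gives
\[
\E_0L(\bm u)L(\bm u')=\big(1-(1-\alpha)^2b\big)^{-k}\le(1-b)^{-k}.
\]
Let $\mathcal Z=\int L\dd\mu_{\bm t}$ and $\mathcal Z_O=\iint\mathbf 1_{b\in O}L(\bm u)L(\bm u')\dd\mu_{\bm t}\dd\mu_{\bm t}$, so that $\mathcal Z_O\le\mathcal Z^2$. In the noisy model, the conditional probability of $\{b\in O\}$ is
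\[
\E_0[\mathcal Z_O/\mathcal Z]\le\E_0\sqrt{\mathcal Z_O}\le\sqrt{\E_0\mathcal Z_O}.
\]
Couple the noises for different $\alpha$ by a Brownian motion. By martingale convergence, the posterior converges weakly to the noiseless posterior as $\alpha\downarrow0$. The law of $(\bm u,\bm u')$ therefore converges as well, and the bound passes to the limit because $O$ is open.
\end{proof}

The next lemma replaces the local limit theorems used in \cite{DMM}.

\begin{lemma}\label{lem:tail}
For $0\le a<1$,
\[
\E\sqrt{\mu_{\bm t}^{\otimes2}\big(\Re\langle\bm u,\bm u'\rangle\ge a\big)}\le(1-a^2)^{m/4}e^{-ma^4/516}.
\]
\end{lemma}
\begin{proof}
The event is $\sum_iE_i(\cos\theta_i-a)\ge0$, with independent uniform angles $\theta_i$. Put $\kappa=a/(1-a^2)$, and let $I_0(s)=\E e^{s\cos\theta_1}$. Chernoff's bound shows that the probability is at most
\[
\prod_ie^{-\kappa aE_i}I_0(\kappa E_i)=(1-a^2)^{m/2}\prod_i\frac{f_a(E_i)}{f_0(E_i)},\qquad
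f_a(s)=\frac{e^{-s/(1-a^2)}I_0(\kappa s)}{\sqrt{1-a^2}} .
\]
Polar coordinates show that $f_a$ is the density of $\frac{1+a}2g_1^2+\frac{1-a}2g_2^2$, where $g_1,g_2$ are independent standard Gaussians. Its second moment is $2+a^2$. By convexity, its fourth moment is at most $\E g_1^8=105$. With $\rho=\int\sqrt{f_af_0}$, the Cauchy--Schwarz inequality gives
\[
a^4=\Big(\int s^2(f_a-f_0)\Big)^2\le\int\big(\sqrt{f_a}-\sqrt{f_0}\big)^2\cdot2\int s^4(f_a+f_0)\le2(1-\rho)\cdot2(105+24).
\]
So $\rho\le e^{-a^4/516}$. The expected square root of the Chernoff bound is $(1-a^2)^{m/4}\rho^m$.
\end{proof}

When $m=2n-1$, overlaps close to one need a separate argument, given in Appendix \ref{app:noiseless}.

\begin{lemma}\label{lem:near}
If $m=2n-1$, then $\P(b\ge1-m^{-8})\le C/m$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:noiseless}]
Put $c=1-1/m$ and $a_j=\sqrt{1-c^j}$. Let $O_j=\{b:c^{j+3}<1-b<c^{j+1}\}$, and let $\Sigma_j$ be the integral in Lemma \ref{lem:second} for $O=O_j$. On $O_j$ we have $b>a_{j+1}^2$ and $(1-b)^{-k}\le Cc^{-jk}$.

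Under $\mu_{\bm t}^{\otimes2}$, the argument of $\langle\bm u,\bm u'\rangle$ is uniform and independent of $b$. Also
\[
\arccos(a_j/a_{j+1})\ge(a_{j+1}^2-a_j^2)^{1/2}=(c^j/m)^{1/2}.
\]
Hence $\mu_{\bm t}^{\otimes2}(b\in O_j)\le\pi\sqrt m\,c^{-j/2}\mu_{\bm t}^{\otimes2}(\Re\langle\bm u,\bm u'\rangle\ge a_j)$. Since $m-1-2k=2n-1-m$, Lemma \ref{lem:tail} gives
\begin{equation}\label{eq:shell}
\E\sqrt{\Sigma_j}\le Cm^{1/4}\,c^{\,j(2n-1-m)/4}\,e^{-ma_j^4/516}.
\end{equation}

Let $\tau=40\sqrt{\ln m/m}$, and let $J$ be the first index with $a_J^2\ge\tau$. For $j\ge J$ the last factor in \eqref{eq:shell} is at most $m^{-3}$, and these sets $O_j$ cover $(\tau+2/m,1)$.

Suppose $m\le2n-2$. Apply Lemma \ref{lem:second} to $O=(\tau+2/m,1]$, noting that $\{b=1\}$ is a null set for $\mu_{\bm t}^{\otimes2}$. Subadditivity of the square root gives
\[
\P(b\in O)\le Cm^{-11/4}\sum_{j\ge0}c^{j/4}\le C/m .
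\]
Suppose $m=2n-1$. The interval $O=(\tau+2/m,1-m^{-8})$ is covered by the sets $O_j$ with $J\le j\le8m\ln m$. So again $\P(b\in O)\le C/m$, and Lemma \ref{lem:near} handles the remaining values of $b$.

In both cases $\E b\le\tau+C/m$. The theorem follows from \eqref{eq:riskb}.
\end{proof}

Exact recovery at $m=2n$ does not survive any fixed amount of noise.

\begin{corollary}\label{cor:critical}
For every $\sigma>0$ we have $\max\Phi_{2,\sigma}=0$, and so $\dweak(\sigma)\ge2$. Moreover, $\Risk_{m,n}(\sigma)\to1$ whenever $m/n\to2$.
\end{corollary}
\begin{proof}
Take $m=2n-1$. Theorem \ref{thm:noiseless} and the last inequality in \eqref{eq:sandwich}, at noise levels $\sigma/2<\sigma$, show that $q(\sigma)=0$ when $\delta=2$. By \eqref{eq:qhaar}, $p_\star=0$. The first inequality in \eqref{eq:sandwich} then applies to every sequence with $m/n\to2$.
\end{proof}

\section{Conclusions and Future Work}
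We have determined the asymptotic Bayes risk of phase retrieval with subsampled Haar and bi-unitarily invariant matrices, outside a countable set of parameters. We have also found the exact number of noiseless Haar measurements at which recovery begins. Several questions remain.

\paragraph{Exceptional Parameters} At a noise level where $q$ jumps, \eqref{eq:sandwich} only places the risk between the two one-sided values. The answer there may depend on lower order terms in $m/n$.

\paragraph{Other Priors and Channels} We have treated complex signals and channels with additive Gaussian noise, whereas the conjecture in \cite{MLKZ} also includes real signals, unbounded priors and general channels. For an i.i.d.\ prior with $\nu(\{0\})>0$, our proof gives the mutual information and the lower bound on the risk, but not the matching upper bound.

\paragraph{Structured Sensing Matrices} Our proofs use exact unitary invariance. They do not apply to coded diffraction patterns.

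\appendix
\section{Proofs from Section \ref{sec:MI}}\label{app:MI}
\subsection{Proof of Lemma \ref{lem:scalar}}
Write $Y=\varphi(Z,a)+N$. Then $\psi(w)$ is the entropy of $Y$ given $(\omega,a)$, minus the entropy of $N$. Decreasing $w$ amounts to further conditioning, so $\psi$ is nondecreasing. The Gaussian bound on entropy gives
\[
\psi(w)\le\tfrac12\E\big\|\varphi(Z,a)-\E[\varphi(Z,a)\mid\omega,a]\big\|^2 .
\]
The right side tends to zero with $w$. For Lipschitz $\varphi$, or for $\varphi=|z|^2/\sigma$, it is at most $Cw$. Since $Cw\le\ln(1+\gamma w)$ on $[0,1]$ for $\gamma\ge e^C-1$, the last claim follows.

For $Z\sim\CN(0,1)$ and an independent $G'\sim\CN(0,1)$, the chain rule gives
\begin{equation}\label{eq:Iz}
I_z(s):=\MI(Z;Y,\sqrt s\,Z+G'\mid a)=\ln(1+s)+\psi\Big(\frac1{1+s}\Big).
\end{equation}
In particular, $\psi$ is continuous on $(0,1]$. Fact \ref{fact:immse} and Jensen's inequality give $I_z''\le-(I_z')^2$, so $e^{I_z}$ is concave. The function $e^{\psi(w)}=w\,e^{I_z((1-w)/w)}$ is the perspective of $e^{I_z}$ restricted to a line. It is therefore concave.\qed

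\subsection{Proof of Lemma \ref{lem:stability}}
We suppress $T$. We have
\begin{equation}\label{eq:density}
\imath_f=-\ln\int\exp\Big(-\tfrac12\|f(\theta)+N-f(\theta')\|^2+\tfrac12\|N\|^2\Big)P(\mathrm d\theta').
\end{equation}
Let $\theta'$ be a posterior sample in the model $f$, and let $\E'$ be the average over it. Put $R=f(\theta)+N-f(\theta')$ and $R'=(g-f)(\theta)-(g-f)(\theta')$. By Jensen's inequality,
\[
\imath_g-\imath_f\le\tfrac12\E'\big[\|R+R'\|^2-\|R\|^2\big].
\]
The triple $(\theta',T,Y)$ has the same law as $(\theta,T,Y)$. Hence $\E\|R\|^2=p$ and $\E\|R'\|^2\le4\Delta^2$. It follows that $\E(\imath_g-\imath_f)_+\le2\sqrt p\,\Delta+2\Delta^2$. Exchanging $f$ and $g$ completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:conc}}
By Lemma \ref{lem:stability}, we may assume that $\varphi$ is bounded and Lipschitz. Write all the observations as $f(\bm x)+\bm N$, with $\bm N$ a standard real Gaussian vector. For $\|\bm x\|\le C\sqrt n$, we have $\|f(\bm x)\|\le C\sqrt m$. On this set, $f$ is $C$-Lipschitz in $\bm x$, and $C\sqrt m$-Lipschitz in each of $\bm U$ and $\bm V$. Formula \eqref{eq:density} then shows the following:
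\begin{itemize}
\item $\imath$ is $C\sqrt m$-Lipschitz in $\bm N$;
\item $\imath$ is $C\sqrt m(\sqrt m+\|\bm N\|)$-Lipschitz in $\bm U$ and in $\bm V$;
\item $\imath$ changes by at most $C(1+\|N_i\|)$ when $a_i$ is changed;
\item $\imath$ is $C(\sqrt m+\|\bm N\|)$-Lipschitz in $\bm x$.
\end{itemize}
An $L$-Lipschitz function of a Haar unitary matrix of size $m$, in the Frobenius metric, has variance at most $CL^2/m$ \cite{Meckes}. Combining this with the Gaussian Poincar\'e inequality and the Efron--Stein inequality gives $\mathrm{Var}(\imath\mid\bm x)\le Cm$.

It remains to control $\E[\imath\mid\bm x]$. For the uniform prior it is constant, by unitary invariance. For an i.i.d.\ prior it is $C\sqrt m$-Lipschitz, and it is invariant under permutations of the entries of $\bm x$. If $\tilde{\bm x}$ is an independent copy of $\bm x$, the two empirical laws converge in $W_2$ to the same limit. Hence $\E\min_\Pi\|\bm x-\Pi\tilde{\bm x}\|=o(\sqrt n)$, where $\Pi$ ranges over permutations. This gives $\E\big|\E[\imath\mid\bm x]-\E\imath\big|=o(m)$.\qed

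\subsection{Proof of Lemma \ref{lem:pure}}
Realize the Gaussian observation as the path $s\bm h+\bm W_s$, where $\bm W$ is a complex Brownian motion with $\E\bm W_s\bm W_s^\UH=s\bm I$. Let $\mathcal F_s$ be all the data at time $s$. Let $\imath_s$, $\hat{\bm h}_s$ and $\bm C_s$ be the corresponding information density, posterior mean and posterior covariance.

By Fact \ref{fact:immse}, $u_d(s)=d^{-1}\E\|\bm h-\hat{\bm h}_s\|^2$ is the derivative of the concave function $\E\imath_s/d$. Since $j$ is differentiable at $s_0$, we have $u_d(s_0)\to j'(s_0)$, and
\[
e(\alpha):=\limsup_{d\to\infty}\big[u_d(s_0)-u_d(s_0+\alpha)\big]\to0\qquad\text{as }\alpha\downarrow0 .
\]
Because $\hat{\bm h}_s$ is a martingale, for $s\in[s_0,s_0+\alpha]$ we have
\begin{equation}\label{eq:mart}
\E\|\hat{\bm h}_s-\hat{\bm h}_{s_0}\|^2=d\,[u_d(s_0)-u_d(s)]\le d\,(e(\alpha)+o(1)).
\end{equation}

It\^o's formula gives the pointwise form of the I-MMSE identity \cite{VW}:
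\[
\imath_{s_0+\alpha}-\imath_{s_0}=\int_{s_0}^{s_0+\alpha}\|\bm h-\hat{\bm h}_s\|^2\dd s+2\Re\int_{s_0}^{s_0+\alpha}\langle\bm h-\hat{\bm h}_s,\mathrm d\bm W_s\rangle .
\]
The stochastic integral has variance $O(d)$. So the first integral, divided by $\alpha d$, is within $o(1)$ of its mean in $L^1$. By \eqref{eq:mart}, it is also within $C\sqrt{e(\alpha)}+o(1)$ of $d^{-1}\|\bm h-\hat{\bm h}_{s_0}\|^2$ in $L^1$. Letting $\alpha\downarrow0$ proves the first claim.

Fact \ref{fact:immse} gives $\int_0^\infty\E\|\bm C_s\|^2\dd s\le Cd$. So some $s\in[s_0,s_0+\alpha]$ has $\E\|\bm C_s\|^2\le Cd/\alpha$. Now
\[
\bm C_{s_0}=\E[\bm C_s\mid\mathcal F_{s_0}]+\mathrm{Cov}(\hat{\bm h}_s\mid\mathcal F_{s_0}),
\]
and the norm of the last matrix is at most its trace. By \eqref{eq:mart}, $\limsup\E\|\bm C_{s_0}\|/d\le e(\alpha)$ for every $\alpha$. Since $\|\bm C_{s_0}\|\le Cd$, the second claim follows.\qed

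\section{Proof of Lemma \ref{lem:near}}\label{app:noiseless}
Here $2k=m-1$. Absorbing the true phases into the columns of $\bm B$, we may write $u_i=\sqrt{t_i}$ when estimating quantities at the true signal. Consider the restriction of $\bm B$ to $\{\bm v\in\R^m:\bm v\perp\bm u\}$, as a real linear map into $\C^k\cong\R^{m-1}$. In orthonormal bases it equals $\bm M/\sqrt2$, where $\bm M$ is an $(m-1)\times(m-1)$ standard real Gaussian matrix independent of $\bm t$. Let $s_{\min}$ be the least singular value of this restriction.

\paragraph{No other solution is close to the signal.} Suppose $\bm B\bm u'=\bm0$ and $|u_i'|^2=t_i$ for all $i$, with $b<1$. Choose the phase of $\bm u'$ so that $\langle\bm u,\bm u'\rangle\ge0$, and put $\bm v=\bm u'-\bm u\ne\bm0$. Then
\[
\Im\bm v\perp\bm u,\qquad 2u_i\Re v_i=-|v_i|^2,\qquad\bm B\,\Im\bm v=\mathrm i\,\bm B\,\Re\bm v .
\]
Consequently,
\[
\|\bm v\|\le\Big(1+\frac{\|\bm B\|_{op}}{s_{\min}}\Big)\|\Re\bm v\|\le\Big(1+\frac{\|\bm B\|_{op}}{s_{\min}}\Big)\frac{\|\bm v\|^2}{2\min_i\sqrt{t_i}} .
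\]
With probability at least $1-C/m$, we have $\min_it_i\ge m^{-3}$, $\|\bm B\|_{op}\le C\sqrt m$ and $s_{\min}\ge m^{-3/2}$. The first bound follows from $\P(t_i\le x)\le mx$. The second is the standard Gaussian norm bound. The third follows from $\P(\|\bm M^{-1}\|_{op}\ge x)\le2.35\sqrt m/x$ \cite{SST}. On this event,
\[
1-b\ge\|\bm v\|^2/2\ge m^{-7}/C .
\]
Hence $\P(1-m^{-8}\le b<1)\le C/m$.

\paragraph{The signal has small posterior weight.} Fix $\bm t$. Parametrize the candidates modulo global phase by $u_i(\bm\theta)=\sqrt{t_i}e^{\mathrm i\theta_i}$, with $\theta_m=0$. Let $p_0$ be the standard Gaussian density of $\bm B$, and let $\bm B_-$ denote its first $m-1$ columns. The equation $\bm B\bm u(\bm\theta)=\bm0$ determines the last column. The pair $(\bm\theta,\bm B_-)$ has density $(2\pi)^{-2k}\pi^kt_m^{-k}p_0(\bm B)$.

The map $(\bm\theta,\bm B_-)\mapsto\bm B$ is between spaces of equal dimension. Its Jacobian is $t_m^{-k}J(\bm B,\bm\theta)$, where $J$ is the absolute Jacobian of $\bm\theta\mapsto\bm B\bm u(\bm\theta)\in\R^{2k}$. At the true $\bm\theta$,
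\[
J=2^{-k}|\det\bm M|\prod_{i=1}^m\sqrt{t_i}>0\quad\text{almost surely}.
\]
Indeed, the derivatives of $\bm u(\bm\theta)$, projected orthogonally to $\bm u$, have Gram matrix $(t_i\mathbf 1_{i=j}-t_it_j)_{i,j<m}$, whose determinant is $\prod_{i\le m}t_i$.

By the area formula, $\bm B$ has density $p_0\mathcal Z$ given $\bm t$, where
\[
\mathcal Z(\bm B)=\sum_{\bm\theta:\,\bm B\bm u(\bm\theta)=\bm0}W(\bm B,\bm\theta),\qquad W=\frac{\pi^k}{(2\pi)^{2k}J},
\]
and the posterior gives mass $W/\mathcal Z$ to each solution. In particular, $\E[1/\mathcal Z]\le1$. At the true signal,
\[
\ln W=-k\ln(2\pi)-\ln|\det\bm M|-\frac12\sum_i\ln t_i .
\]
The variable $(\det\bm M)^2$ is distributed as a product of independent $\chi^2_j$ variables, $1\le j<m$. Therefore $\E\ln|\det\bm M|=\frac12(m\ln m-m)+O(\ln m)$. Also $\E\sum_i\ln t_i=-m(\ln m+\gamma_E)+O(1)$, where $\gamma_E$ is Euler's constant. Both variables have variance $O(m)$. Thus
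\[
\E\ln W=-\frac{\ln(2\pi)-1-\gamma_E}2\,m+O(\ln m),\qquad\frac{\ln(2\pi)-1-\gamma_E}2=0.1303\ldots>\frac18 .
\]
Chebyshev's inequality gives
\[
\P(b=1)=\E[W/\mathcal Z]\le\P(W>e^{-m/8})+e^{-m/8}\,\E[1/\mathcal Z]\le C/m .
\]
Together with the previous step, this proves the lemma.\qed

\section{Comparison with the Replica Prediction}\label{app:replica}
For a function $f$ on $[0,\infty)$, put $f^*(u)=\sup_{s\ge0}[f(s)-su]$. Let $c(u)=u-1-\ln u$ and $L_\gamma(s)=\int\ln(1+s+\delta\gamma\lambda)\,\nu(\mathrm d\lambda)$, and let $I_z$ be as in \eqref{eq:Iz}. Conjecture 2.1 of \cite{MLKZ} is stated for the free entropy, in terms of overlaps $q_x,q_z$. With $u=1-q_x$ and $v=1-q_z$, it predicts that $m^{-1}\MI(\bm x;\bm y\mid\bm A)$ converges to
\begin{equation}\label{eq:MLKZ}
\inf_{u,v\in(0,1]}\Big\{\frac{I_x^*(u)-c(u)}\delta+I_z^*(v)-c(v)+\sup_{\gamma\ge0}\Big[\frac{L_\gamma^*(u)}\delta-\gamma v\Big]\Big\}.
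\end{equation}

To see that this equals \eqref{eq:RS}, we show that
\begin{equation}\label{eq:dual}
\inf_{\gamma\ge0}[f(\gamma)+\psi^\circ(\gamma)]=\inf_{v\in(0,1]}[f^*(v)+I_z^*(v)-c(v)]
\end{equation}
for every continuous concave $f$ with slopes in $[0,1]$. Put $\kappa=I_z^*-c$. Since $\ln(1+s)=\inf_{v\in(0,1]}[sv+c(v)]$, formula \eqref{eq:Iz} gives
\[
\psi^\circ(\gamma)=\sup_{s\ge0}[I_z(s)-\ln(1+s+\gamma)]=\sup_{v\in(0,1]}[\kappa(v)-\gamma v].
\]
Let $s(v)$ be the maximizer in $I_z^*(v)$. Then $\kappa'(v)=1/v-1-s(v)$. This is nonnegative because $I_z'(s)\le1/(1+s)$. It is nonincreasing because $I_z''\le-(I_z')^2$, that is, because $1/I_z'(s)-s$ is nondecreasing. So $\kappa(v)=\inf_{\gamma\ge0}[\psi^\circ(\gamma)+\gamma v]$. Substituting $f(\gamma)=\inf_{v\in(0,1]}[f^*(v)+\gamma v]$ and exchanging the infima proves \eqref{eq:dual}.

Apply \eqref{eq:dual} first with $f=I_x$ and the linear channel, for which $(\psi,I_z)=(\ell_\gamma,L_\gamma)$. Then, for fixed $u$, apply it with the original channel and $f(\gamma)=L_\gamma^*(u)/\delta$. This function is concave with slopes in $[0,1]$, because $L_\gamma(s)$ is jointly concave and $\nu$ has mean one. These two steps turn \eqref{eq:RS} into \eqref{eq:MLKZ}.

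The conjecture as printed in \cite{MLKZ} allows an arbitrary left factor $\bm U$. Some assumption on $\bm U$ is necessary. Take \eqref{eq:model} with the uniform prior, $m=2n$, $\bm U=\bm I$ and all singular values equal to one. Half of the measurements are then pure noise, so the information per measurement is at most $\frac12\ln(1/\sigma)+O(1)$ for small $\sigma$. By Corollary \ref{cor:critical}, formula \eqref{eq:RS} instead gives $\psi(1)=\ln(1/\sigma)+O(1)$.

\end{document}
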